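\documentclass[11pt,oneside]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\bR{\mathbb{R}}
\def\bT{\mathbb{T}}
\def\bP{\mathbb{P}}
\def\cD{\mathcal{D}}
\def\cK{\mathcal{K}}
\def\cL{\mathcal{L}}
\def\cN{\mathcal{N}}
\def\fm{\mathfrak{m}}
\def\sT{\mathsf{T}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}

\title{Finite-Time Blow-Up of the Forced Navier-Stokes System\\ with Hyper-Dissipation -- High Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that no power $\beta>1$ of the Laplacian prevents singularities in the forced Navier-Stokes system in all dimensions. If $d\ge C\beta^5/(\beta-1)^4$, with $C$ absolute, there is a finite-energy flow on $\bR^d$ that starts from rest and becomes unbounded in finite time, while the force stays bounded in every Sobolev space. If two or three directions are periodic, the force is $C^\infty$ in space and time through the singularity. For $\beta\geq 2$ this shows that Lions' condition for global regularity, $d\le 4\beta-2$, is optimal up to a constant factor. The solutions are asymptotically discretely self-similar across an axis, and they satisfy the `turbulent' derivative-ratio condition of Gruji\'c and Xu at every order. That regularity criterion therefore fails in the presence of a regular force. The blow-up is driven by the hyper-dissipation itself, whose semigroup amplifies the maximum of a function by a factor exponential in the dimension.
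\end{abstract}

\section{Introduction}

We study the hyper-dissipative (HD) Navier-Stokes (NS) system
\begin{equation}\label{NS}
\partial_tu+(-\Delta)^\beta u+u\cdot\nabla u+\nabla p=f,\qquad \dv u=0,\qquad u(\cdot,0)=u_0,
\end{equation}
with $\beta>1$, in dimension $d$. Throughout, $A=(-\Delta)^\beta$, $H^\infty=\bigcap_sH^s$, and $\bP$ is the Leray projection.

\medskip

Lions \cite{Lions} proved that regular data and forces give global regular solutions when $d\le4\beta-2$. Tao \cite{Tao09} and Barbato, Morandin and Romito \cite{BMR} went logarithmically beyond this threshold. In the opposite direction, Tao \cite{Tao16} obtained blow-up for an averaged nonlinearity.

\medskip

Gruji\'c and Xu \cite{GX} proposed that the Laplacian is itself critical, so that any $\beta>1$ excludes the plausible singularities. Their main theorem \cite[Theorem 4.1]{GX} is stated for $f=0$, all $\beta>1$ and all $d\ge3$. It asserts regularity up to time $T$ in a `turbulent scenario', which in essence means that
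\begin{equation}\label{turb}
\frac{\|D^ku(t)\|_\infty^{1/(k+1)}}{\|D^{2k}u(t)\|_\infty^{1/(2k+1)}}\le c_*\,(T-t)^{-\frac{\beta-1}{2k+1}}
\end{equation}
for a range of $k$. For $d=3$ they deduce that profiles of amplitude $(T-t)^{-\alpha_t}$ and width $(T-t)^{\alpha_x}$ cannot blow up if $\alpha_t<\alpha_x+\beta-1$. This region contains the self-similar exponents. The approach is continued in \cite{FG,Phiri}; see \cite{AB} for an analysis of its counterpart at $\beta=1$.

\medskip

Singularities are now known for weaker dissipation. Building on \cite{CM}, C\'ordoba, Mart\'inez-Zoroa and Zheng \cite{CMZ} obtained forced blow-up for small $\beta$. OpenAI \cite{OAI} constructed blow-up with a smooth force for $\beta=1$, $d=3$, and Lei and Ren \cite{LR} simplified the proof. Alp\"oge and Buckmaster have announced a computer-assisted unforced example, also for $\beta=1$, $d=3$ (see \cite{LR,NGS}). We know of no earlier singularity for \eqref{NS} with $\beta>1$ and a regular force, in any dimension.

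\medskip

Our main result, \emph{Theorem~\ref{main}}, provides one for every $\beta>1$. It states that if
\begin{equation}\label{dim}
d\ \ge\ C_0\,\frac{\beta^5}{(\beta-1)^4},
\end{equation}
where $C_0$ is an absolute constant, then some force $f\in C([0,T];H^\infty(\bR^d))$ drives the fluid from rest to infinite velocity at time $T$. For $\beta\ge2$ it is enough that $d\geq 16C_0\beta$, which is Lions' threshold up to a constant factor.

\medskip

The next theorem places these solutions inside the turbulent scenario. Write $\bR^d=\bR^n_x\times\bR^q_z$ with $q\in\{2,3\}$ and $n$ even.

\begin{theorem}\label{ratio}
Assume \eqref{dim}, let $0<\gamma\le\frac12$, and put $\alpha_x=\frac1{2\beta}$, $\alpha_t=\frac{2\beta-1+\gamma}{2\beta}$. The solution given by Theorem~\ref{main} has the following properties as $t\uparrow T$.

\smallskip\noindent
(i) $\|u(t)\|_\infty\approx(T-t)^{-\alpha_t}$, and uniformly in $x$,
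\[
u(x,0,t)=(T-t)^{-\alpha_t}\Big[U_*\Big(\frac{x}{(T-t)^{\alpha_x}},\log(T-t)\Big)+o(1)\Big],
\]
where $U_*$ is smooth, nonzero, and periodic in its last argument.

\smallskip\noindent
(ii) For every $k\ge1$,
\begin{equation}\label{ourratio}
\frac{\|D^ku(t)\|_\infty^{1/(k+1)}}{\|D^{2k}u(t)\|_\infty^{1/(2k+1)}}\le C_k\,(T-t)^{-\frac{k(\alpha_t-\alpha_x)}{(k+1)(2k+1)}} .
\end{equation}
The same bound holds for the derivatives $\partial_\upsilon^k(u\cdot e)$, for any unit vector $\upsilon\in\bR^n$ and any $e\in\bR^d$ not orthogonal to $\bR^n$.

\smallskip\noindent
(iii) If $\gamma<2(\beta-1)^2$, then $\alpha_t<\alpha_x+\beta-1$, and for every $k\geq1$ and $c_*>0$ condition \eqref{turb} holds near $T$.
\end{theorem}

\begin{remark}
One would most like to have blow-up for all $d>4\beta-2$, in particular for $d=3$ and $1<\beta<\frac54$, and with $f=0$. We do not prove this. Our dimension is large, and our force is not zero and is not claimed to be analytic. Thus Theorem~\ref{ratio} does not literally contradict the unforced statement in \cite{GX}. It shows that the statement becomes false once a regular force is admitted.
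\end{remark}

We now describe the mechanism. A columnar vortex has no self-interaction, so it evolves by $e^{-tA}$. For $\beta>1$ this semigroup has no maximum principle, and in high dimensions its norm on $L^\infty$ is exponentially large. A weak oscillating stress on a thin annulus can therefore create a much faster vortex near the axis. We arrange that the new vortex is centrifugally unstable on a much smaller annulus.

There, short waves grow from super-polynomially small seeds supplied by the force. An axial shear then raises their frequency until the dissipation removes them. Their Reynolds stress is the next weak stress, and the process repeats. Waves of length $h$ need only have amplitude $h^\beta\ll h$, so they are weakly nonlinear. This is a second use of $\beta>1$.

\medskip

The use of such \emph{pulses}, with positive combinations of their fluxes matching a prescribed stress, is due to OpenAI \cite{OAI}; see also \cite{LR}. It draws on short-wave instability theory \cite{FV,LH} and on convex integration \cite{DS}. Building a singularity scale by scale while keeping the force regular goes back to \cite{CM}. The new ingredients are the hyper-diffusive amplification, which replaces the collapsing core of \cite{OAI}, and a symmetry class in which all mean errors are absorbed by a linear equation. No result of these papers is used in the proofs.

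\medskip

Section~\ref{s2} reviews swirling flows and oscillatory fields. Section~\ref{s3} establishes the amplification, Section~\ref{s4} states and proves the main theorem, and Section~\ref{s5} proves Theorem~\ref{ratio}.

\section{A Review of Swirling Flows and Oscillatory Fields}\label{s2}

We work on $\bR^n_x\times\bR^q_z$ (the \emph{whole-space case}) or on $\bR^n_x\times\bT^q_z$ (the \emph{periodic case}), where $\bT=\bR/2\pi\mathbb Z$, $q\in\{2,3\}$, and $n=d-q\ge4$ is even. The standard basis of $\bR^q$ is $e_1,\dots,e_q$. Identify $\bR^n$ with $\mathbb C^{n/2}$, let $J$ be multiplication by $i$, and put
\[
r=|x|,\qquad e_r=x/r,\qquad e_\theta=Jx/r .
\]

All our fields are \emph{equivariant} under the unitary group acting on $x$. Such a field has the form
\[
v=v_re_r+v_\theta e_\theta+v_z,\qquad v_z\in\bR^q,
\]
with components depending on $(r,z)$. We call $v^\flat=v_\theta e_\theta+v_z$ its \emph{tangential part}. Since $v_re_r$ is an $x$-gradient and $v_\theta e_\theta$ is solenoidal, the map $v\mapsto v^\flat$ is a bounded Fourier multiplier in $x$. If $\dv v=0$, then
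\begin{equation}\label{rad}
v_re_r=-\nabla_x\Delta_x^{-1}\dv_zv_z .
\end{equation}

If a symmetric tensor $\sT$ is a sum of products of equivariant fields, then
\begin{equation}\label{stress}
(\dv_x\sT)^\flat=\cD(\sT_{r\theta},\sT_{rz}),\qquad
\cD(\sigma_\theta,\sigma_z):=r^{-n}\partial_r(r^n\sigma_\theta)\,e_\theta+r^{1-n}\partial_r(r^{n-1}\sigma_z).
\end{equation}
For $U=F(r,z)Jx+g(r,z)$ with $g\in\bR^q$, and for equivariant $w$,
\begin{equation}\label{lin}
\begin{gathered}
U\cdot\nabla w+w\cdot\nabla U=g\cdot\nabla_zw+\mathsf Bw+w_z\cdot\nabla_zU,\\
\mathsf Bw=-2Fw_\theta\,e_r+b\,w_r\,e_\theta+w_r\,\partial_rg,\qquad b=2F+r\partial_rF .
\end{gathered}
\end{equation}
Both formulas follow from $Jx\cdot\nabla_xw=w_re_\theta-w_\theta e_r$. Centrifugal instability corresponds to $\Phi:=-2Fb>0$.

\medskip

A field $M=F(r)Jx+g(r)$ is called \emph{columnar}. Its self-interaction $M\cdot\nabla M=-F^2x$ is a gradient. Set
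\[
D=n+2=2N .
\]
By Bochner's identity \cite[Ch.~IV, \S3]{SW}, a radial multiplier acts on $F(r)x_i$ through its action on $F$, viewed as a radial function on $\bR^D$. Suppose that
\begin{equation}\label{meanlin}
\partial_tM+AM+\cD(\sigma_\theta,\sigma_1e_1)=0,\qquad g=g_1e_1 .
\end{equation}
Then $F$ and $G=\partial_rg_1/r$ solve the following equations on $\bR^D$:
\begin{equation}\label{FG}
\partial_tF+AF=-r^{-n-1}\partial_r(r^n\sigma_\theta),\qquad \partial_tG+AG=-\Delta(\sigma_1/r).
\end{equation}

We also use the standard WKB expansion of a Fourier multiplier \cite[Ch.~VIII, \S7]{Taylor}. The singularity of the symbol at the origin plays no role, because the phase is non-stationary.

\begin{lemma}\label{wkb}
Let $\Psi$ be real and smooth on a fixed-size neighborhood $\mathcal O$ of $\supp a$, with $|\nabla\Psi|\ge\frac12$. There are rotation-covariant differential operators $A_l$, with $A_0=|\nabla\Psi|^{2\beta}$ and with coefficients depending smoothly on finitely many derivatives of $\nabla\Psi$, such that the following holds. Given $s$ and $L$, for all large $K$,
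\[
\Big\|h^{2\beta}A(ae^{i\Psi/h})-e^{i\Psi/h}\sum_{l<K}h^lA_la\Big\|_{H^s}\le \Pi\,|\mathcal O|^{1/2}h^L,\qquad 0<h<1 .
\]
Here $\Pi$ is a polynomial in the sup norms of finitely many derivatives of $a$ and $\nabla\Psi$. The estimate may be differentiated in a parameter.
\end{lemma}

\section{Amplification by Hyper-Diffusion}\label{s3}

In this section $A$ acts on $\bR^D$, $N\ge\beta$ is large, and $C,C_1,\dots$ denote absolute constants. Let $K_s$ be the kernel of $e^{-sA}$, and let $\cK(s)$ be $|\mathbb S^{D-1}|$ times its value on the unit sphere. By scaling, for radial $\phi$,
\begin{equation}\label{center}
(e^{-sA}\phi)(0)=\int_0^\infty\phi(r)\,\cK(sr^{-2\beta})\,\frac{dr}r,\qquad
\|K_s\|_{L^1}=\frac1{2\beta}\int_0^\infty|\cK(s')|\,\frac{ds'}{s'} .
\end{equation}
Combining $\int_0^\infty s^{w/2\beta-1}e^{-s|\xi|^{2\beta}}ds=\Gamma(w/2\beta)|\xi|^{-w}$ with the formula for the Riesz kernel gives
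\begin{equation}\label{mellin}
\fm(w):=\int_0^\infty\cK(s)\,s^{w/2\beta}\,\frac{ds}s
=2\beta\,2^{-w}\,\frac{\Gamma(1+w/2\beta)\,\Gamma(N-w/2)}{\Gamma(1+w/2)\,\Gamma(N)}
\end{equation}
for $0<\re w<D$. Since $K_1(x)=O(|x|^{-D-2\beta})$ \cite{MYZ}, the identity extends to $-2\beta<\re w<D$. Put
\[
H=\max_{y\in\bR}|\fm(2iy)| .
\]

\begin{lemma}\label{kernel}
Let $L\ge10$ and $N\ge C(L)\beta^5/(\beta-1)^4$. Then $H\ge N^{L\beta^2/(\beta-1)}$, the maximum is attained at some $y_*\in[1,N^3]$, and
\begin{equation}\label{kbound}
|\cK(s)|\le N^CH\min\{s,1/s\}^{1/2\beta},\qquad\|K_s\|_{L^1}\le N^CH .
\end{equation}
\end{lemma}

\begin{proof}
From \eqref{mellin},
\begin{equation}\label{modulus}
|\fm(2iy)|^2=4\beta^2\,\frac{\pi y/\beta}{\sinh(\pi y/\beta)}\prod_{j=1}^{N-1}\Big(1+\frac{y^2}{j^2}\Big).
\end{equation}
The product is at least $\frac{\sinh\pi y}{\pi y}e^{-y^2/(N-1)}$. Hence, for $y>0$,
\[
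|\fm(2iy)|^2\ge\exp\Big(\pi y\big(1-\tfrac1\beta\big)-\frac{y^2}{N-1}\Big),
\]
and optimizing in $y$ gives $\log H\ge(1-1/\beta)^2(N-1)$. Taking $y=\beta N$ in \eqref{modulus} gives $H\ge(\beta/5)^N$. The first bound proves the claimed lower bound for $\beta\le25$, and the second proves it for $\beta\ge25$.

By \eqref{modulus}, $|\fm(2iy)|\le CN$ for $|y|\le1$, and $|\fm(2iy)|\le e^{-|y|/N}$ for $|y|\ge N^3$. This locates $y_*$.

For $\re\zeta\ge\frac12$ we have $|\Gamma'(\zeta)/\Gamma(\zeta)|\le\log(2+|\zeta|)+C$. Therefore
\[
|\fm(\pm1+2iy)|\le C(N+|y|)^2|\fm(2iy)|,\qquad\int_\bR|\fm(\pm1+2iy)|\,dy\le N^CH .
\]
Mellin inversion on the lines $\re w=\pm1$ gives the first bound in \eqref{kbound}. The second follows from \eqref{center}.
\end{proof}

We use this gain to make a weak stress reproduce, at a small scale $\rho$, the unstable profile $F=3-2r^2$, $G=1$. A small absolute constant $\epsilon_0$ will be fixed in Lemma~\ref{cycle}. Let $\eta=N^{-6}$, and let $\chi(r)$ be a rescaled standard bump supported in $|r-1|\le\eta/2$, with $\int\chi^2dr=1$. Write $|F|_1=|F|+|\partial_rF|$.

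\begin{proposition}\label{pump}
Assume \eqref{dim} and $0<\gamma\le\frac12$. There are $R\ge1$ and $\rho\le\frac14$ with $12R^2\rho^{2\beta}\le1$, and smooth functions $S_\theta(t),S_1(t)$ supported in $[-2R,-\frac1{2R}]$ with
\begin{equation}\label{cone}
|S_1|\le S_\theta/10,
\end{equation}
such that the following holds. Let $F_*Jx+g_*e_1$ be the solution of \eqref{meanlin} with $(\sigma_\theta,\sigma_1)=\chi^2(S_\theta,S_1)$ that vanishes for $t\le-2R$. Put $G_*=\partial_rg_*/r$ and
\[
\Theta=\rho^{-2\beta-\gamma},\qquad F_j=\Theta^{-j}F_*(\rho^jr,\rho^{2\beta j}t),\qquad G_j=(\rho/\Theta)^jG_*(\rho^jr,\rho^{2\beta j}t).
\]
Then, for $|r-1|\le\eta$ and $-3R\le t\le0$,
\begin{equation}\label{profile}
|F_*|_1+|G_*|+|F_1-(3-2r^2)|_1+|G_1-1|+\sum_{j\ge2}\big(|F_j|_1+(j+1)^2|G_j|\big)\le\epsilon_0 .
\end{equation}
\end{proposition}

\begin{proof}
\emph{The values at the origin.} The sources in \eqref{FG} are $\phi_FS_\theta$ and $\phi_GS_1$, where
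\[
\phi_F=-r^{-n-1}(r^n\chi^2)',\qquad\phi_G=-\Delta(\chi^2/r).
\]
These two functions and their derivatives of order at most four are bounded by $N^C$.

Write $\widetilde\phi(w)=\int\phi\,r^{w-1}dr$ and $X=\widetilde{\chi^2}$. By \eqref{center} and \eqref{mellin}, a source $\phi(r)(-t)^{w/2\beta-1}$ acting on $t<0$, with $\re w=0$, produces the value $\fm(w)\widetilde\phi(w)$ at $(x,t)=(0,0)$. Integration by parts gives
\begin{gather*}
\widetilde{\phi_F}(w)=(w-D)X(w-2),\qquad\widetilde{\phi_G}(w)=-(w-2)(w-D)X(w-3),\\
\widetilde{\Delta\phi_F}(w)=(w-2)(w-D)(w-2-D)X(w-4).
\end{gather*}

Take $w=w_*=2iy_*$. The three values of $X$ above are $1+O(N^{-3})$, and their ratios are $1+O(\eta)$. The number $(w_*-2)(w_*-2-D)$ has imaginary part $-2y_*(D+4)$ and modulus at most $CN^3y_*$. So $\widetilde{\Delta\phi_F}/\widetilde{\phi_F}$ has imaginary part of modulus at least $1$ at $w_*$. It follows that the real-linear map
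\begin{equation}\label{linmap}
\mathbb C^2\ni(c,c')\mapsto\re\big(c\,\fm\widetilde{\phi_F},\ c\,\fm\widetilde{\Delta\phi_F},\ c'\fm\widetilde{\phi_G}\big)(w_*)\in\bR^3
\end{equation}
has a right inverse of norm at most $N^C/H$.

Let $\zeta$ be a standard cutoff equal to $1$ on $[1/R,R]$ and supported in $[1/2R,2R]$. For $\kappa>0$ set
\[
S_\theta(-s)=\kappa\,\frac{\zeta(s)}s\big(1+\re(c\,s^{iy_*/\beta})\big),\qquad
S_1(-s)=\kappa\,\frac{\zeta(s)}s\,\re(c's^{iy_*/\beta}).
\]
Then $\kappa^{-1}(F_*,\Delta F_*,G_*)(0,0)$ is an affine function of $(c,c')$. By \eqref{kbound}, its linear part differs from \eqref{linmap} by at most $N^CHR^{-1/2\beta}$. Its constant part is at most $N^C(1+HR^{-1/2\beta})$, because $\fm(0)=2\beta$.

Choose $R=N^{C_1\beta}$ with $C_1$ large. Then every vector of length at most $HN^{-C_2}$ is attained with $|c|,|c'|\le\frac1{20}$, and these bounds imply \eqref{cone}. Taking $\kappa=6DN^{C_2}\Theta\rho^{-2}/H$, we can thus arrange that
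\begin{equation}\label{jet}
F_*(0,0)=3\Theta,\qquad\Delta F_*(0,0)=-4D\Theta\rho^{-2},\qquad G_*(0,0)=\Theta/\rho .
\end{equation}

\emph{The profile near the origin.} For $S=S_\theta,S_1$ we have $\|S\|_{L^1}\le\kappa N^C$ and $\|S'\|_{L^1}\le\kappa N^CR$. Use Duhamel's formula and \eqref{kbound}, putting all derivatives on the source. For $i\le4$ and $l\le1$ this gives
\[
\|\partial_t^l\partial_{x_1}^i(F_*,G_*)\|_\infty\le N^{C_3}R^l\,\Theta\rho^{-2},
\]
with $C_3$ independent of $\rho$. Restricted to a line through the origin, $F_*$ and $G_*$ are even, and $\partial_r^2F_*(0)=\Delta F_*(0)/D$.

By Taylor's formula, \eqref{jet} and $\Theta^{-1}\le\rho^{2\beta}$, the terms of \eqref{profile} involving $F_j$ and $G_j$, $j\ge1$, add up to at most
\[
CN^{C_3}\big(\rho+R^2\rho^{2\beta-2}\big).
\]
Choose $\rho=N^{-C_4\beta/(\beta-1)}$ with $C_4$ large. Then this is at most $\epsilon_0/2$, and $12R^2\rho^{2\beta}\le1$.

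\emph{The effect on the annulus itself.} Since $e^{-tA}$ contracts $L^2$, the $H^2(\bR^D)$ norms of $F_*$ and $G_*$ are at most $\kappa N^C|\mathbb S^{D-1}|^{1/2}$. For radial $\phi$,
\[
|\phi(r)|^2\le2\int_r^\infty|\phi\phi'|\,dr'\le\frac{2\|\phi\|_2\|\nabla\phi\|_2}{|\mathbb S^{D-1}|\,r^{D-1}} .
\]
Apply this to $F_*$, $\partial_rF_*$ and $G_*$, noting that $r^{D-1}\approx1$ on the annulus. We obtain
\[
|F_*|_1+|G_*|\le N^C\kappa\le N^{C\beta^2/(\beta-1)}/H .
\]
By Lemma~\ref{kernel}, this is at most $\epsilon_0/2$ when $C_0$ is large.
\end{proof}

\section{Finite-Time Blow-Up with Dissipation Degree $\beta>1$ -- The Forced Case}\label{s4}

We can now state the main theorem.

\begin{theorem}\label{main}
There is an absolute constant $C_0$ with the following property. Let $\beta>1$, let $d$ satisfy \eqref{dim}, and let $0<\gamma\le\frac12$. In both the whole-space and the periodic case there are $T>0$, a force $f$, and a solution $u\in C^\infty([0,T);H^\infty)$ of \eqref{NS} with $u_0=0$, such that
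\[
\sup_{t<T}\|u(t)\|_2<\infty,\qquad 0<\limsup_{t\uparrow T}\,(T-t)^{\frac{2\beta-1+\gamma}{2\beta}}\|u(t)\|_\infty<\infty .
\]
The force is smooth for $t<T$, and it has the following regularity up to $T$.

\smallskip\noindent
(a) On $\bR^d$, $f\in C^{j_0}([0,T];H^\infty)$. Here $j_0\ge0$ is any prescribed integer with $n\ge8\beta(j_0+2)$, and $j_0=0$ is always allowed.

\smallskip\noindent
(b) On $\bR^n\times\bT^q$, $f\in C^\infty([0,T];H^\infty)$, and $f$ vanishes to infinite order at $T$.
\end{theorem}

Solutions in this class are unique, by the energy estimate for differences. So the flow from rest has no regular continuation past $T$.

\medskip

From now on $\beta,d,\gamma$ and the objects of Proposition~\ref{pump} are fixed, and constants may depend on them. We put the singular time at $t=0$ and translate at the end. The solution will be a sum of \emph{stages}, $u=\sum_{m\ge m_0}u_m$. For stage $m$ set
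\[
\ell=\rho^m,\qquad\nu=\ell^\gamma,\qquad h=\nu^{1/2\beta},\qquad\vartheta=\vartheta_m=m^{-2},\qquad\delta=\min\{1,\beta-1\}.
\]
Note that $h$ is exponentially small in $m$, and that $\ell\le\nu^2$.

The \emph{stage variables} are defined by writing a velocity as
\[
\Theta^m\ell\ u(x/\ell,\,z,\,\Theta^mt).
\]
In these variables $\nabla$ means $(\nabla_x,\ell\nabla_z)$, and the dissipation is $\nu A_\ell$ with $A_\ell=(-\Delta_x-\ell^2\Delta_z)^\beta$. We write $A_x=(-\Delta_x)^\beta$. The \emph{box} of the stage is the set
\[
|r-1|\le\eta,\qquad-3R\le\nu t\le-\tfrac1{3R}.
\]
In the original time, each box ends before the next one begins.

In the whole-space case, let $\chi_m(z)$ be a cutoff with compact support in $\{|z|<1/m\}$, equal to $1$ on the \emph{plateau} $\{|z|<1/(m+1)\}$, and with derivatives bounded by powers of $m$. In the periodic case, $\chi_m\equiv1$ and the plateau is $\bT^q$. In stage variables put
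\[
\bar M_m=F_*(r,\nu t)Jx+\vartheta g_*(r,\nu t)e_1,\qquad\bar V=\chi_m^2\bar M_m,\qquad\sigma=\chi^2\chi_m^2\,(S_\theta,\vartheta S_1e_1)(\nu t).
\]
Then $\partial_t\bar V+\nu A_x\bar V+\nu\cD\sigma=0$.

\begin{definition}
A stage $u_m$ is \emph{admissible} if the following hold in its own variables.
\begin{enumerate}
\item It is equivariant, divergence-free, and smooth in $t\le0$ with values in $H^\infty$. It vanishes for $\nu t\le-3R$ and for $z\notin\supp\chi_m$.
\item For $\nu t\ge-1/3R$ and $z$ in the plateau, $u_m=\bar M_m+E_m$. Here $E_m$ is columnar, $(\partial_t+\nu A_x)E_m=0$, and $\|E_m(t)\|_{L^2_x}\le h^{\delta/2}$.
\end{enumerate}
\end{definition}

With $u^{<m}=\sum_{m_0\le j<m}u_j$, the force needed to add stage $m$ is, in the original variables,
\[
f_m=\partial_tu_m+Au_m+\bP\dv\big(u_m\otimes u_m+u_m\otimes u^{<m}+u^{<m}\otimes u_m\big).
\]

\begin{proposition}\label{step}
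For each integer $s\geq j_0$ there is $m(s)$, independent of $m_0$ and of the earlier stages, with the following property. Suppose that $m\ge m(s)$, $m>m_0$, and $u_{m_0},\dots,u_{m-1}$ are admissible. Then there is an admissible $u_m$ such that, in stage variables,
\begin{equation}\label{close}
\sup_t\|u_m-\bar V\|_{L^2\cap L^\infty}\le1/m .
\end{equation}
In the whole-space case, $\|f_m\|_{C_t^{j_0}H^s}\le2^{-m}$. In the periodic case, $\|f_m\|_{C^s_tH^s}\le2^{-m}$, and $f_m$ vanishes outside the time interval of the box.
\end{proposition}

In the periodic case one may take $j_0=0$. We prepare the proof with some notation and two lemmas. Fix $s$, take $m$ large, and use the variables of stage $m$.

\medskip

\emph{The background.} On the support of $u_m$, the field $u^{<m}$ coincides with the columnar field
\[
M=\sum_{m_0\le j<m}(\bar M_j+E_j).
\]
The times $\nu t\ge-3R$ correspond, in the variables of an earlier stage $j$, to $\nu_jt\ge-1/4R$. By then $E_j$ has evolved freely for a fixed positive viscous time. So all its derivatives are $O(h_j^{\delta/2})$ in $L^2_x\cap L^\infty_x$, with constants that do not depend on how it was constructed.

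Passing from stage $j$ to stage $m$ multiplies $L^\infty_x$ norms by $(\Theta\rho)^{j-m}$ and $L^n_x$ norms by $(\Theta\rho^2)^{j-m}$. Derivatives only gain further. Since $\Theta\rho^2>\rho^{-\gamma}$ and $h_j^{\delta/2}=h^{\delta/2}\rho^{-(m-j)\gamma\delta/4\beta}$, the resulting geometric series converge. Thus every derivative satisfies
\begin{equation}\label{back}
\|\partial^\iota M\|_{L^n_x\cap L^\infty_x}\le C_\iota,\qquad
\Big\|\partial^\iota\sum_{j<m}E_j\Big\|_{L^\infty_x}\le C_\iota h^{\delta/2}.
\end{equation}

Write $\sum_{j<m}\bar M_j+\bar V=\bar FJx+\bar g$ and $\bar\Phi=-2\bar F(2\bar F+r\partial_r\bar F)$. We have $\vartheta_{m-j}/\vartheta_m\le(j+1)^2$ and $\vartheta_{m-1}/\vartheta_m\to1$. So \eqref{profile} gives, on the box,
\begin{equation}\label{ref}
\bar F=1+O(\epsilon_0),\qquad\partial_r\bar F=-4+O(\epsilon_0),\qquad\partial_r\bar g=\vartheta(1+O(\epsilon_0))e_1 .
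\end{equation}
Here and below, the constants in $O(\epsilon_0)$ are absolute once $m$ is large. Each time derivative of $\bar F$ or $\bar g$ gains a factor $\nu$.

\medskip

\emph{Orders.} A function on the box has \emph{order $\alpha$} if each of its derivatives in $(r,z,t)$ is $O(m^Ch^\alpha)$. A \emph{mean field} has order $\alpha$ if each of its derivatives in $(x,z,t)$ has $L^2_x$ norm $O(m^Ch^\alpha)$, uniformly in $z$ and in $-3R\le\nu t\le0$. The constants may depend on the derivative and on $s$, but not on $m$.

Every operation used to construct $u_m$ will be local in $z$. Hence all mean fields and amplitudes below vanish for $z\notin\supp\chi_m$ and are independent of $z$ on the plateau.

\medskip

\emph{The mean part of the stage.} Let $\hat x,\hat z$ be the Fourier variables and put $\epsilon=1/(s+2)$. In the whole-space case, let $Q$ be a smooth radial multiplier in $x$ that vanishes for $|\hat x|\le\ell^{1-\epsilon}$ and equals $1$ for $|\hat x|\ge2\ell^{1-\epsilon}$. In the periodic case, let $Q=1$.

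The first unknown is a tangential mean field $v$ of order $\delta$, with $x$-spectrum in $\supp Q$. It defines a divergence-free field $V$ by
\[
V^\flat=Q\bar V+v,\qquad V_re_r=-\ell\,\nabla_x\Delta_x^{-1}\dv_zV_z .
\]
The field $\bar V$ is the $x$-divergence of a field of order $0$, and $\ell^{1-\epsilon}\le\nu$. So $(1-Q)\bar V$ has order $2\beta$. By Sobolev's inequality, all derivatives of $V_re_r$ are $O(m^C\ell)$ in $L_x^{2n/(n-2)}\cap L_x^\infty$. By the spectral condition, they are $O(m^C\ell^\epsilon)$ in $L^2_x$.

Put $U=M+V$ and $U^\flat=FJx+g$. On the box, $F-\bar F$ and $g-\bar g$ have order $\delta/2$.

\medskip

\emph{The pulses.} Cover the interval $-2R\le\nu t\le-1/2R$ by consecutive \emph{cycles} lying inside the box. Each cycle consists of $4(q-1)$ consecutive \emph{windows} $|t-t_0|\le m^3$, one for each pair
\[
\tau\in\{\pm\tfrac12\},\qquad\omega\in\{\pm e_2,\dots,\pm e_q\}.
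\]
Let $\xi_0=(4^{1/(2\beta+1)}-1)^{1/2}$ and $\lambda_0=4^{\beta/(2\beta+1)}$. In the window of type $(\tau,\omega)$ we use the axial wave vector
\[
k=\omega-\frac{(1+\tau)\vartheta}{\lambda_0\xi_0}\,e_1 .
\]
In the periodic case we round $k$ to a nearest point of $h\ell\,\mathbb Z^q$, which affects none of the estimates.

For $\xi=\xi_re_r+k$ define the growth rate
\[
\mu(\Phi,\xi_r)=\sqrt\Phi\,\frac{|k|}{|\xi|}-|\xi|^{2\beta}.
\]
It is strictly decreasing in $\xi_r>0$. By \eqref{ref}, $\bar\Phi=4+O(\epsilon_0)$. Hence $\mu(\bar\Phi(r,z,t_0),\cdot)$ has a positive zero $\xi_*(r,z)=\xi_0(1+O(\epsilon_0))$. Define the phase by
\[
\Psi=\frac{k\cdot z}\ell+\varphi,\qquad\varphi=\int_1^r\xi_*\,dr'-\int_{t_0}^tk\cdot g\,dt',\qquad\xi_r=\partial_r\varphi .
\]
Up to a term of order $\delta/2$, $\xi_r$ equals
\[
\bar\xi_r=\xi_*-(t-t_0)\,k\cdot\partial_r\bar g(t_0),
\]
and $-k\cdot\partial_r\bar g\approx m^{-4}$. The \emph{envelope}
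\[
P(r,z,t)=\exp\int_{t_0}^t\mu(\bar\Phi(t_0),\bar\xi_r)\,dt'
\]
does not depend on $v$, and it satisfies
\begin{equation}\label{gauss}
-\log P\approx(t-t_0)^2/m^4 .
\end{equation}

An \emph{amplitude} has order $\alpha$ if each of its derivatives is $O(m^Ch^\alpha P)$, uniformly over the windows. Orders add under multiplication, since $P\le1$. For $j\ge1$ consider the system
\begin{equation}\label{ode}
\cL_j(a,\pi):=\partial_ta+\mathsf Ba+|j\xi|^{2\beta}a+\pi\xi=S,\qquad a\cdot\xi=0,
\end{equation}
with $\mathsf B$ as in \eqref{lin}. We take $a_r$, $a_\theta$ and $a_\perp$ as the independent components of $a$, where $a_\perp$ is the part of $a_z$ orthogonal to $k$. Thus $a_z=a_\perp-\xi_ra_rk/|k|^2$.

\begin{lemma}\label{pulse}
(a) If $S$ has order $\alpha$, then \eqref{ode} has a unique solution with $a=0$ at the start of the window, and this solution has order $\alpha$.

\smallskip\noindent
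(b) For $j=1$ and $S=0$ there is a real solution $(a^0,\pi^0)$ of order $0$ with $a^0_r=P(1+O(\epsilon_0))$ and
\begin{equation}\label{polar}
\Big(a^0_\theta,\ \frac{a^0_1}\vartheta,\ \frac{(a^0_2,\dots,a^0_q)}{\lambda_0\xi_0}\Big)=\frac P{\lambda_0}\big[(2,\tau,-\omega)+O(\epsilon_0)\big].
\end{equation}

\smallskip\noindent
(c) If $v$ changes by a field of order $\alpha'$, then the solution in (a) changes by order $\alpha+\alpha'$, and the solution in (b) changes by order $\alpha'$.
\end{lemma}

\begin{proof}
The $k$-component of \eqref{ode} determines $\pi$. Eliminate $\pi$ and use $\partial_t\xi_r=-k\cdot\partial_rg$. With $\varpi=|\xi|^2/|k|^2$, the vector $Y=(\varpi a_r,a_\theta,a_\perp/\vartheta)$ then solves
\[
\partial_tY=\big(\mathsf M-|j\xi|^{2\beta}\big)Y+S',\qquad
\mathsf M=\begin{pmatrix}0&2F&0\\-b/\varpi&0&0\\-\partial_rg_\perp/(\vartheta\varpi)&0&0\end{pmatrix},
\]
where $S'$ is linear in $S$ and has the same order.

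The eigenvalues of $\mathsf M$ are $0$ and $\pm\lambda$, with $\lambda=\sqrt\Phi\,|k|/|\xi|=\lambda_0(1+O(\epsilon_0))$. The matrix is diagonalized by a bounded matrix with bounded inverse and with time derivative $O(m^{-4})$. Also $\lambda-|\xi|^{2\beta}-\partial_t\log P$ has order $\delta/2$. The window has length $2m^3$, so these two errors have integral $O(1/m)$. Since $|j\xi|\ge|\xi|$, Gronwall's inequality in the diagonal frame bounds the propagator from $t'$ to $t\ge t'$ by
\[
C\,P(t)/P(t').
\]
Duhamel's formula now gives $|Y|\le Cm^Ch^\alpha P$. Derivatives in $(r,z)$ solve the same system with sources that have already been estimated, and time derivatives are read off from the equation. This proves (a).

For (b), start from $P$ times the $\lambda$-eigenvector, normalized by $a_r=1$. The same Gronwall estimate shows that $Y/P$ stays within $O(1/m)$ of the current eigenvector. That eigenvector has
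\[
a_\theta=-b/\lambda,\qquad a_\perp=-\partial_rg_\perp/\lambda,\qquad a_z=a_\perp-\xi_rk/|k|^2 .
\]
Inserting \eqref{ref} and the definition of $k$ gives \eqref{polar}. Derivatives are estimated as in (a).

For (c), note that $F$, $g$ and $\varphi$ change by order $\alpha'$. Hence so do the coefficients and the initial eigenvector. Apply the estimates above to the equation for the difference.
\end{proof}

Let $\psi(t)$ be a standard cutoff supported inside the window and equal to $1$ on its middle half. By \eqref{gauss}, $P\le e^{-cm^2}$ wherever $\psi\ne1$. This is smaller than every power of $h$.

\begin{lemma}\label{cycle}
If $\epsilon_0$ is a small enough absolute constant, there is in each window a function $\theta(r,z)$ of order $0$ such that
\[
\Sigma:=\tfrac12\,\psi^2\chi^2\chi_m^2\,\theta^2\,a^0_r\,(a^0_\theta,a^0_z)\qquad\text{satisfies}\qquad\int_{\rm cycle}(\Sigma-\sigma)\,dt=0
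\]
for every cycle and all $(r,z)$. If $v$ changes by order $\alpha'$, then so does $\theta$.
\end{lemma}

\begin{proof}
Rescale the components as in \eqref{polar}. By Lemma~\ref{pulse}, the integral of $\frac12\psi^2a^0_r(a^0_\theta,a^0_z)$ over a window equals
\[
I\,\big[(2,\tau,-\omega)+O(\epsilon_0)\big],\qquad I=\frac1{2\lambda_0}\int\psi^2P^2dt\approx m^2 .
\]
By \eqref{cone}, the integral of $\sigma$ over the cycle is $\chi^2\chi_m^2\,S_0\,(1,\varsigma,0)$, with constants $0\le S_0\le Cm^3$ and $|\varsigma|\le\frac1{10}$.

The vectors $(2,\tau,-\omega)$ span $\bR^{q+1}$, and
\[
(1,\varsigma,0)=\sum_{\tau,\omega}\frac{1+8\tau\varsigma}{8(q-1)}\,(2,\tau,-\omega).
\]
All the coefficients are at least $\frac1{30}$. For the perturbed vectors, add the correction of least norm to these coefficients. For small $\epsilon_0$ this gives coefficients $c_{\tau,\omega}\ge\frac1{60}$ that depend smoothly on the vectors. Take $\theta=S_0^{1/2}(c_{\tau,\omega}/I)^{1/2}$.
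\end{proof}

\begin{proof}[Proof of Proposition~\ref{step}]
Call a term \emph{negligible} if it contributes $O(\ell)$ to the $C^s_tH^s$ norm of $f_m$. Since $\ell$ is a fixed power of $h$, all terms of sufficiently high order are negligible.

\medskip\noindent\emph{Step 1: the oscillatory residual.}
For an amplitude $a$ with $a\cdot\xi=0$, put
\[
W_j[a]=h\dv\Big(\frac{k\otimes a-a\otimes k}{ij|k|^2}\,e^{ij\Psi/h}\Big),
\]
with the divergence taken in the first index. This field is divergence-free, because the tensor is antisymmetric. Since $\nabla\Psi=\xi+\ell\nabla_z\varphi$, it equals $(a+h\tilde a)e^{ij\Psi/h}$, where $\tilde a$ has the same order as $a$.

The second unknown is a finite family $y=(y_j)_{j\ge1}$ in each window. Each $y_j$ is a pair consisting of an amplitude orthogonal to $\xi$ and a scalar amplitude, both of order $\delta$ and supported in $\supp(\chi\chi_m)$. Set
\[
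(a_1,\pi_1)=\tfrac12\chi\chi_m\theta\,(a^0,\pi^0)+y_1,\qquad(a_j,\pi_j)=y_j\quad(j\ge2),
\]
and define the negative indices by complex conjugation. In each window let
\[
w=h^\beta\psi\sum_{j\ne0}W_j[a_j],\qquad p_w=h^{\beta+1}\psi\sum_{j\ne0}\frac{\pi_j}{ij}\,e^{ij\Psi/h}.
\]
The stage is $u_m=V+w$. We write $\langle\cdot\rangle$ for the zeroth harmonic in $\Psi/h$.

By the choice of the phase,
\[
(\partial_t+\ell g\cdot\nabla_z)\Psi=\ell\,g\cdot\nabla_z\varphi .
\]
Use this, \eqref{lin}, and Lemma~\ref{wkb} in the variables $(x,z/\ell)$, with $K$ so large that the remainder is negligible. Up to negligible terms we obtain
\begin{multline}\label{osc}
\partial_tw+\nu A_\ell w+U\cdot\nabla w+w\cdot\nabla U+\dv\big(w\otimes w-\langle w\otimes w\rangle\big)+\nabla p_w\\
=2h^\beta\psi\re\sum_{j\ge1}\big(\cL_jy_j+\cN_j(v,y)\big)e^{ij\Psi/h}.
\end{multline}
The terms with $\psi'$ or $\psi^2-\psi$ are among the negligible ones. The expression $\cN_j$ is a finite sum of terms of three kinds:
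\begin{itemize}
\item terms with a factor $h$, from $\tilde a$, from the operators $A_l$ with $l\ge1$, and from $\nabla\pi_j$;
\item terms with a factor $\ell/h\le h$ or smaller, from $V_r$ and from $\ell\nabla_z$ falling on $\varphi$, on $U$ or on an amplitude;
\item quadratic terms, with the factor $h^{\beta-1}$.
\end{itemize}
Apart from this factor, each term is a product of one or two derivatives of amplitudes with a coefficient of order $0$. The coefficient depends smoothly on finitely many derivatives of $U^\flat$, $V_r/\ell$ and $\varphi$. Therefore
\begin{equation}\label{lipN}
\text{$\cN_j$ has order $\delta$, and changes by order $\alpha+\delta$ when $(v,y)$ changes by order $\alpha$.}
\end{equation}

\medskip\noindent\emph{Step 2: the mean residual.}
What remains of $f_m$ is
\begin{equation}\label{split}
\mathcal R+(1-Q)\bP\dv\sT,\qquad\mathcal R=\partial_tV+\nu A_\ell V+Q\bP\dv\sT,
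\end{equation}
where
\[
\sT=V\otimes V+M\otimes V+V\otimes M+\langle w\otimes w\rangle .
\]
By \eqref{back}, $\sT$ has order $0$. The field $\mathcal R$ is divergence-free with $x$-spectrum in $\supp Q$. By \eqref{rad}, it is therefore enough to make $\mathcal R^\flat$ of high order.

The symbols of $A_\ell$ and $\bP\dv$ are homogeneous in $(\hat x,\ell\hat z)$, of degrees $2\beta$ and $1$, and are smooth away from the origin. Expand them in powers of $\ell\hat z$, keeping the terms of degree less than $K'$, where $K'\ge2\beta$. On $\supp Q$ we have $\ell/|\hat x|\le\ell^\epsilon$. Hence the remainders are bounded by
\[
C\,\ell^{\epsilon K'}|\hat z|^{K'}(1+|\hat x|)^{2\beta},
\]
and are negligible for large $K'$. A term of degree $i\ge1$ is a differential operator in $z$, with symbol bounded by $C\ell|\hat z|^i(1+|\hat x|)^{2\beta}$. (For $A_\ell$ only even $i$ occur.) In the periodic case $V$ and $\sT$ do not depend on $z$, so only the terms of degree zero are present.

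By \eqref{stress}, the terms of degree zero contribute
\[
\partial_tV^\flat+\nu A_xV^\flat+Q\cD(\sT_{r\theta},\sT_{rz}),\qquad
(\sT_{r\theta},\sT_{rz})=V_r\,(U_\theta,U_z)+\langle w_r(w_\theta,w_z)\rangle .
\]
The tensor $V_re_r\otimes U^\flat$ is $\ell$ times a field of order $0$. This follows from \eqref{back} and H\"older's inequality with exponents $\frac{2n}{n-2}$ and $n$. The wave stress is $\nu\Sigma$, plus $\nu$ times products that contain either a component of $y$ or a factor $h$.

Now subtract $Q$ applied to the equation for $\bar V$, and use $\ell/\nu\le h$. Up to negligible terms,
\begin{equation}\label{mean}
\mathcal R^\flat=\partial_tv+\nu A_xv+\nu Q\cD(\Sigma-\sigma)+\nu\cN_0(v,y).
\end{equation}
Here $\cN_0$ has $x$-spectrum in $\supp Q$ and has order $\delta$. It changes by order $\alpha+\delta$ when $v$ changes by order $\alpha$ and $y$ changes by order $\alpha+\delta$.

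We need two facts about the operator $\partial_t+\nu A_x$ with zero data at $\nu t=-3R$.
\begin{enumerate}
\item[(I)] If $S$ has order $\alpha$, then the source $\nu S$ produces a solution of order $\alpha$. Indeed, the semigroup contracts $L^2_x$, and the time interval has length $3R/\nu$.
\item[(II)] If in addition $S$ is supported in the cycles and has zero integral over each, then the solution has order $\alpha+2\beta$. Indeed, $S=\partial_t\Xi$ with $\Xi$ of order $\alpha$, because a cycle has length $O(m^3)$. The solution is $\nu\Xi$ plus the response to $-\nu^2A_x\Xi$, and (I) applies.
\end{enumerate}
By Lemma~\ref{cycle}, fact (II) applies to $Q\cD(\Sigma-\sigma)$. It also applies to the difference of this term for two choices of $v$.

\medskip\noindent\emph{Step 3: iteration.}
Start from $(v^0,y^0)=0$. Given $(v^i,y^i)$, define $y^{i+1}$ by Lemma~\ref{pulse}(a) from
\[
\cL_jy^{i+1}_j=-\cN_j(v^i,y^i),
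\]
with the coefficients of $\cL_j$ computed from $v^i$. Then define $v^{i+1}$ by
\[
(\partial_t+\nu A_x)v^{i+1}=-\nu Q\cD\big(\Sigma(v^i)-\sigma\big)-\nu\cN_0(v^i,y^{i+1}).
\]
Each step involves finitely many harmonics. By \eqref{lipN}, (I) and (II), all iterates have order $\delta$.

Suppose that $(v^i,y^i)-(v^{i-1},y^{i-1})$ has order $i\delta$. By \eqref{lipN} and Lemma~\ref{pulse}(c), $y^{i+1}-y^i$ has order $(i+1)\delta$. By (I), (II) and the property of $\cN_0$, the same holds for $v^{i+1}-v^i$. So the hypothesis holds for all $i$ by induction. Consequently, at $(v^i,y^i)$ the amplitudes on the right side of \eqref{osc}, and the right side of \eqref{mean}, have order at least $i\delta$.

Stop at an index $i=i(s)$ for which these are negligible. Only finitely many constants have been used, so the construction is valid for all $m\ge m(s)$.

\medskip\noindent\emph{Step 4: conclusion.}
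In the periodic case $Q=1$, so $f_m$ is negligible. After the box, $w=0$ and $V$ is a columnar solution of the free equation, so $f_m=0$ there.

In the whole-space case, the term $(1-Q)\bP\dv\sT$ of \eqref{split} remains. In the original variables it has $x$-frequencies at most $2\ell^{-\epsilon}$. Its $z$-derivatives cost powers of $m$, and each time derivative costs $\Theta^m\le\ell^{-3\beta}$. Its norm in $C^{j_0}_tH^s$ is thus at most
\[
Cm^C\,\Theta^{m(j_0+2)}\,\ell^{\,1+n/2-\epsilon s}\le Cm^C\ell,
\]
because $n\ge8\beta(j_0+2)$. As $\ell\le4^{-m}$, the bounds on $f_m$ follow.

Estimate \eqref{close} follows from the bounds on $v$, $(1-Q)\bar V$, $V_r$ and $w$. Finally, on the plateau we have $V_r=0$, and all terms containing $\nabla_z$ vanish. So there the source for $v$ vanishes after the box. Thus $E_m=v-(1-Q)\bar M_m$ evolves freely after the box. It has order $\delta$, so $\|E_m\|_{L^2_x}\le h^{\delta/2}$ for large $m$. Hence $u_m$ is admissible.
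\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $m_0\ge m(j_0+1)$. Let $u_{m_0}$ be the divergence-free field with tangential part $\bar V$. Its radial part lies in $H^\infty$, because $\bar V$ is an $x$-divergence. This stage is admissible with $E_{m_0}=0$, and its force $f_{m_0}$ is smooth up to $t=0$ with values in $H^\infty$. In the periodic case, $f_{m_0}$ is supported in the box.

For $m>m_0$, apply Proposition~\ref{step} with $s=s_m$, where $s_m\to\infty$ so slowly that $m\ge m(s_m)$. The sums $u=\sum u_m$ and $f=\sum f_m$ are locally finite for $t<0$, and
\[
\partial_tu+Au+\bP\dv(u\otimes u)=f .
\]
The bounds on $f_m$ give (a) and (b). Both $u$ and $f$ vanish at $t=-T$, where $T=4R\rho^{2\beta m_0}$.

By \eqref{close}, in the original variables,
\[
\|u_m\|_\infty\le C(\Theta\rho)^m,\qquad\|u_m\|_2\le C(\Theta\rho^{1+n/2})^m .
\]
The second bound is summable, so the energy is bounded. Stage $m$ vanishes for $t\le-3R\rho^{2\beta m}$, and $\Theta\rho=\rho^{-(2\beta-1+\gamma)}$. So the first bound gives
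\begin{equation}\label{upper}
\|u(t)\|_\infty\le C(-t)^{-\alpha_t},\qquad\alpha_t=\frac{2\beta-1+\gamma}{2\beta}.
\end{equation}
By \eqref{back}, \eqref{ref} and \eqref{close}, we have $|u|\ge\frac12(\Theta\rho)^m$ on the box of stage $m$ at $z=0$, for large $m$. This gives the lower bound on the upper limit. Translating time by $T$ completes the proof.
\end{proof}

\section{Realizing Rescaled Blow-Up Profiles}\label{s5}

We prove Theorem~\ref{ratio}, keeping the singular time at $t=0$. For $t<0$ define
\[
\mathcal U(x,t)=\sum_{m\in\mathbb Z}\Theta^mF_*(\rho^{-m}r,\rho^{-2\beta m}t)\,Jx .
\]
The terms with large positive $m$ vanish. As in \eqref{back}, the series and its derivatives converge in $L^n_x\cap L^\infty_x$. Moreover,
\[
\mathcal U(\rho x,\rho^{2\beta}t)=\Theta\rho\,\mathcal U(x,t).
\]
Hence $\mathcal U=(-t)^{-\alpha_t}U_*\big(x/(-t)^{\alpha_x},\log(-t)\big)$ with $U_*$ periodic in its last argument.

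At $z=0$, stage $m$ differs from the $m$-th term of this series by $o((\Theta\rho)^m)$. This follows from \eqref{close} and $\vartheta_m\to0$. The terms with $m<m_0$ have a bounded sum. Therefore
\begin{equation}\label{asym}
\|u(\cdot,0,t)-\mathcal U(\cdot,t)\|_\infty=o\big((-t)^{-\alpha_t}\big).
\end{equation}

We claim that $\mathcal U(\cdot,t)$ is not identically zero at any time. During a box this follows from \eqref{profile}. Between boxes, $\mathcal U$ evolves by $e^{-tA}$. So if it vanished at such a time, it would still vanish at the start of the next box, which is impossible.

Fix $\upsilon$ and $e$ as in (ii), and let $k\ge0$. The field $\mathcal U$ is a radial function times $Jx$, and $e$ has a nonzero projection on $\bR^n$. So $\mathcal U(\cdot,t)\cdot e$ is a nonzero element of $L^n_x$, and it cannot be a polynomial in the direction $\upsilon$. Hence for each $t$ there is a test function $\phi$ with
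\[
\int(\mathcal U\cdot e)\,\partial_\upsilon^k\phi\,dx\ne0 .
\]
By continuity and compactness, finitely many test functions give a uniform lower bound over one period of $U_*$. Rescale them, use \eqref{asym}, and integrate by parts. For $t$ near $0$ this yields
\begin{equation}\label{lower}
\|\partial_\upsilon^k(u\cdot e)(t)\|_\infty\ge c_k\,(-t)^{-\alpha_t-k\alpha_x}.
\end{equation}
The case $k=0$, together with \eqref{upper} and \eqref{asym}, proves (i).

\medskip

Let $N_k$ denote either $\|D^ku(t)\|_\infty$ or $\|\partial_\upsilon^k(u\cdot e)(t)\|_\infty$. The Landau--Kolmogorov inequality gives $N_k\le C_kN_0^{1/2}N_{2k}^{1/2}$. By \eqref{upper} and \eqref{lower},
\[
\frac{N_k^{1/(k+1)}}{N_{2k}^{1/(2k+1)}}\le C_k\,N_0^{\frac1{2k+2}}\,N_{2k}^{-\frac1{(2k+1)(2k+2)}}\le C_k\,(-t)^{-\frac{k(\alpha_t-\alpha_x)}{(k+1)(2k+1)}},
\]
which is (ii). Finally,
\[
\alpha_t-\alpha_x=\frac{2\beta-2+\gamma}{2\beta}<\beta-1\quad\Longleftrightarrow\quad\gamma<2(\beta-1)^2,
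\]
and (iii) follows. This completes the proof of Theorem~\ref{ratio}.

\begin{remark}
The precise hypothesis in \cite[Theorem 4.1]{GX} concerns the derivatives of each component along one direction. The exponent of $T-t$ there is
\[
-\frac{\beta-1}{2k+1}+\frac{(2\beta-1)(d-2)}{4(2k+1)^2}.
\]
On $\bR^d$, choose orthonormal coordinates in which no axis is orthogonal to $\bR^n$. If $\gamma<2(\beta-1)^2$, part (ii) gives the ratio bound with this exponent, for every component and all large $k$.
\end{remark}

\end{document}
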